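\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ccal{\mathcal{C}}

\begin{document}

\begin{center}
{\bf\Large Every open Riemann surface\\ embeds harmonically in $\R^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\begin{quote}\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that every open Riemann surface embeds into $\R^3$ by harmonic functions, and that the embedding can be chosen proper if the surface has finite topology. The dimension three is optimal. In particular, the unit disc admits a proper harmonic embedding into $\R^3$, which disproves a conjecture of Alarc\'on and L\'opez.

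\noindent{\bf Keywords}\hspace*{0.1cm}
Riemann surface, harmonic map, proper embedding, dominating spray

\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
30F15, 31A05, 53C43, 53A05.
\end{quote}

\section{Introduction}\label{sec:intro}

Let $M$ be an open Riemann surface. A \emph{harmonic embedding} $M\to\R^n$ is an immersion with harmonic components which is a homeomorphism onto its image. It is \emph{proper} if preimages of compact sets are compact. Greene and Wu \cite{GW} proved in 1975 that every open Riemannian manifold of dimension $d$ has a proper harmonic embedding into $\R^{2d+1}$. This raises the question of the smallest possible target dimension.

For Riemann surfaces their theorem gives $\R^5$. In that dimension the embedding can also be made conformal, hence minimal \cite{AFL}, and Vrhovnik \cite{Vr} showed that it can be reached by an isotopy from any nonflat conformal minimal immersion. All these results obtain injectivity from general position. Alarc\'on and L\'opez \cite{AL} went below that range by constructing a proper harmonic embedding of every open Riemann surface into $\R^4$. In \cite[Remark~1.3]{AL} they asked whether four is the smallest harmonic embedding dimension, expecting that it is, and they conjectured that \emph{the unit disc $\D$ has no proper harmonic embedding into $\R^3$}.

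There is evidence for rigidity in dimension three. By a theorem of Heinz \cite{He}, there is no harmonic diffeomorphism $\D\to\R^2$. Every open Riemann surface admits a proper conformal minimal immersion into $\R^3$ \cite{AL12}, but curves of self-intersection are stable under perturbations. The only properly embedded simply connected minimal surfaces are the plane and the helicoid \cite{MR}, so the conjecture holds for conformal maps. Many nonconformal examples were found by Connor, Li and Weber \cite{CLW}, but these are parametrized by punctured compact surfaces, which are parabolic.

We show that nonconformal harmonic embeddings are far more flexible. Recall that $M$ has \emph{finite topology} if it is the complement of finitely many points and pairwise disjoint closed discs in a compact Riemann surface.

\begin{theorem}\label{thm:main}
Every open Riemann surface of finite topology admits a proper harmonic embedding into $\R^3$.
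\end{theorem}

\begin{corollary}\label{cor:disc}
There is a proper harmonic embedding $\D\to\R^3$. Thus the conjecture of Alarc\'on and L\'opez is false.
\end{corollary}

If properness is not required, no assumption on the surface is needed.

\begin{theorem}\label{thm:all}
Every open Riemann surface admits a harmonic embedding into $\R^3$.
\end{theorem}

The dimension is sharp in both theorems, because a surface of positive genus does not embed in the plane.

Our maps have the form $(x,F)\colon M\to\R\times\C$. We first embed a thin ribbon $K\subset M$, which carries the topology of $M$, so that $F$ maps $bK$ injectively into the unit circle. Near $bK$ the height $x$ is then irrelevant for injectivity. We make it oscillate there so rapidly that the rest of $M$ splits into many half-planes. On each half-plane, $F$ is a rotated copy of one fixed map $\Lambda$ plus a term of slower growth. The main new ingredient is this map $\Lambda$, whose modulus increases along every radius (Lemma~\ref{lem:frame}). Its rotated copies stay apart and absorb the errors of approximation.

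Making a hyperbolic end proper changes the conformal structure slightly. We repair this by a scheme resembling that of \cite[Lemma~3.1 and Claim~4.2]{Vr}: the initial object is placed in a small dominating spray, the approximation is carried out for all members of the spray at once, and the parameter is then adjusted to cancel the defect. In \cite{Vr} the spray dominates periods, while here it dominates conformal moduli. Adjusting moduli by a fixed point argument goes back, for embeddings into $\C^2$, to Globevnik and Stens\o nes \cite{GS}. Our ribbons are modelled on Scherk's saddles \cite{JS}, the map $\Lambda$ on Riesz products, and the oscillating height was suggested by Bishop's quasiconformal folding \cite{Bi}.

We do not prove properness for surfaces of infinite topology.

\begin{problem}
Does every open Riemann surface of infinite topology admit a proper harmonic embedding into $\R^3$?
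\end{problem}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects classical tools. In Section~\ref{sec:frame} we construct $\Lambda$ and give a short direct proof of Corollary~\ref{cor:disc}. Ribbons are treated in Section~\ref{sec:ribbons}, the half-planes in Section~\ref{sec:combs}, and the passage between the two in Section~\ref{sec:fine}. The theorems are proved in Sections~\ref{sec:proof} and~\ref{sec:all}.

\section{Notation and preliminaries}\label{sec:prelim}

We write $bK$ for the boundary of $K$. Positive constants are denoted by $c$ and $C$. In Sections~\ref{sec:frame} and~\ref{sec:combs} they are absolute unless stated otherwise. The solution of a Dirichlet problem with bounded data always means the integral of the data against harmonic measure. We use the following facts.

\smallskip
\emph{The Rad\'o--Kneser--Choquet theorem} (RKC; see \cite[Chapter~3]{Du}). Let $F$ be a bounded harmonic map from a Jordan domain to $\C$. Suppose that its boundary values have at most finitely many jumps, are not collinear, and run once and weakly monotonically around a convex curve. Then $F$ is a diffeomorphism onto the interior of their convex hull.

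\emph{Rad\'o's lemma} (ibid.). If a nonconstant harmonic function on a Jordan domain, continuous up to the boundary, vanishes at a critical point, then it changes sign at least four times along the boundary.

\emph{Beurling's estimate} \cite[Chapter~III]{GM}. Planar Brownian motion started within distance $\varepsilon$ of a continuum of diameter at least $r$ hits it before moving a distance $r$ with probability at least $1-C\sqrt{\varepsilon/r}$.

\emph{The harmonic Runge theorem} \cite{Ma}. If $L\subset M$ is compact and $M\setminus L$ has no relatively compact components, then functions harmonic near $L$ are uniform limits on $L$ of harmonic functions on $M$.

\begin{lemma}\label{lem:potential}
Let $\{|z|<2\}$ be a coordinate disc in an open Riemann surface $M$, and let $\alpha$ be a smooth real $1$-form supported in $\{|z|\le3/2\}$. There is a function $E$ on $M$ with $d{*}dE=d\alpha$ and $|E|\le C\|\alpha\|_{C^1}$, where $C$ is absolute.
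\end{lemma}

\begin{proof}
Solve the equation with Neumann boundary conditions on the members of an exhaustion of $M$. Then $\|dE\|_{L^2}\le\|\alpha\|_{L^2}$. After subtracting a constant, interior estimates give the bound on $\{|z|\le7/4\}$, and the maximum principle gives it elsewhere. Pass to a convergent subsequence.
\end{proof}

\section{Harmonic maps that escape monotonically}\label{sec:frame}

We write $w=se^{i\theta}$.

\begin{lemma}\label{lem:frame}
Let $10\le S\le\infty$ and $\varepsilon>0$. There is a harmonic map $\Lambda\colon\{|w|<S\}\to\C$ with $\Lambda(0)=1$ and the following properties.
\begin{itemize}
\item[\rm(i)] $|\nabla\Lambda|\le C$ on $\{|w|\le4\}$.
\item[\rm(ii)] $s\,\partial_s|\Lambda|\ge\frac13\min\{s,s^2\}$.
\item[\rm(iii)] If $w,w'$ lie on the same radius and $\big|\log|\Lambda(w)/\Lambda(w')|\big|\le\eta$, where $\varepsilon\le\eta\le1/20$, then $|\Lambda(w)/\Lambda(w')-1|\le C\sqrt\eta$.
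\item[\rm(iv)] $|\Lambda(w)|\to\infty$ as $|w|\to S$.
\end{itemize}
If $S=\infty$, one may take $\varepsilon=0$.
\end{lemma}

\begin{proof}
Let
\[
\Lambda_0(w)=1+i\,\Re w-\tfrac14\Re(w^2),\qquad\text{so that}\qquad
|\Lambda_0|^2=1+\frac{s^2}2+\frac{s^4}{16}\cos^22\theta .
\]
Then $s\partial_s|\Lambda_0|\ge|\Lambda_0|-|\Lambda_0|^{-1}\ge\frac25\min\{s,s^2\}$ and $|\partial_s\arg\Lambda_0|\le2/|\Lambda_0|$. For $s\ge1$ it follows that $|\partial_s\arg\Lambda_0|\le C\partial_s\log|\Lambda_0|$. On a subinterval of $[0,1]$ of length $l$, the argument changes by at most $2l$ while $\log|\Lambda_0|$ grows by at least $cl^2$. This proves the lemma for $S=\infty$.

Let $S<\infty$, and write $\Lambda_n(r,\theta)$ for the value at $Sre^{i\theta}$. Given a harmonic polynomial $\Lambda_n$ of degree $d$ with $|\Lambda_n|\ge1$, and a large integer $N$, let $\Lambda_{n+1}$ be the harmonic polynomial with boundary values $\Lambda_n(1,\theta)\Lambda_0(e^{iN\theta})$. Comparing the Fourier modes one by one gives
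\begin{equation}\label{eq:product}
\Lambda_{n+1}(r,\theta)=\Lambda_n(r,\theta)\,\Lambda_0(r^Ne^{iN\theta})+E,
\end{equation}
where $|E|\le C_n(1-r)r^{N-d}$ and $|\partial_rE|\le C_n(1+N(1-r))r^{N-d-1}$. Hence
\[
\partial_r|\Lambda_{n+1}|\ge\partial_r|\Lambda_n|+cNr^{2N}-C_n'r^{N/2}\ge\partial_r|\Lambda_n|-o(1)\,r\qquad(N\to\infty).
\]
Also $\Lambda_{n+1}\to\Lambda_n$ on compact subsets of the disc. If $N$ is large enough at each step, the sequence therefore converges to a harmonic map $\Lambda$ satisfying (i) and (ii).

Since $|\Lambda_0|\ge\sqrt{3/2}$ on the unit circle, we have $|\Lambda_n|>(3/2)^{n/2}$ on some circle $r=r_n<1$. We choose the later steps so that this remains true for $\Lambda$. Then (iv) follows from (ii).

In \eqref{eq:product}, the second factor is nearly $1$ for $r\le1-N^{-1/2}$, and the first is nearly constant in $r$ for $r\ge1-N^{-1/2}$. We may thus arrange the following for all $n$ and $\theta$. After a monotone change of parameter, the curve $r\mapsto\log\Lambda_n(r,\theta)$ is $\varepsilon$-close to the curve $\log\Lambda_0([0,S]e^{i\theta})$ followed by $n$ translates of curves $\log\Lambda_0([0,1]e^{i\theta'})$. Along each piece the real part increases by more than $1/5$. Two points as in (iii) correspond to points of this model whose real parts differ by at most $4\eta\le1/5$. These lie on one piece or on two consecutive ones, so (iii) follows from the case of $\Lambda_0$.
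\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Let $Y$ be large and take $\Lambda$ with $S=10$ and $\varepsilon=1/Y$. On the strip $\{x+iy:|y|<Y+\log10\}$, which is biholomorphic to $\D$, set
\[
F(x,y)=y/Y+\Lambda(e^{y-Y-ix})-\Lambda(e^{-y-Y-ix}).
\]
The map $(x,F)$ is harmonic, and it is proper by (iv). We fix $x$ and show that the odd function $y\mapsto F(y)$ is an injective immersion. Put $s=e^{y-Y}$.

For $0\le y\le Y/2$ we have $\partial_yF=1/Y+O(e^{-Y/2})$. For $y\ge Y/2$ we have $F=\Lambda(se^{-ix})+Y^{-1}\log s+O(e^{-Y})$ in $C^1$. If in addition $s\le2$, then
\[
\Re(\bar F\partial_yF)\ge\frac{s^2}6+\frac1{3Y}-\frac{Cs(1+|\log s|)}Y>0 .
\]
So $|F|$ increases strictly from $y=0$ to $s=2$. By (ii), its values for $s\ge2$ exceed those for $s\le1$.

Suppose that $F(y)=\pm F(y')$ with $y\ne y'$ both nonnegative. By the above, $s,s'\ge1$. In this range (ii) gives $|F(y)-F(y')|\ge(\frac13-\frac2Y)|y-y'|$, which excludes the plus sign and shows that $\partial_yF\neq0$. The minus sign would give $\Lambda(se^{-ix})/\Lambda(s'e^{-ix})=-1+O(1/Y)$, contrary to (iii).
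\end{proof}

\section{Ribbons}\label{sec:ribbons}

Fix points $e_a=e^{i\theta_a}$ with $0<\theta_1<\theta_2<\dots<\pi$. A \emph{pair} $\{a,b\}$ consists of an odd and an even index, and its \emph{chord} is $[e_a,e_b]$. A \emph{schedule} is a sequence of events at heights $h_1<h_2<\cdots$. Between consecutive events, finitely many pairs with disjoint chords are present. An event is the \emph{birth} of a pair of new indices, the \emph{death} of a pair, or a \emph{saddle}. A saddle replaces two opposite sides of an inscribed quadrilateral by the other two, and the quadrilateral must miss all other chords present. We use two kinds of schedules.
\begin{itemize}
\item[(A)] The schedule is finite. The births come first, then the saddles, and then all pairs die.
\item[(B)] The schedule is infinite, only pairs $\{2i-1,2i\}$ are born, and there are no deaths.
\end{itemize}

For each index $a$ take the strip $\{(h,v):0\le v\le1\}$, where $h$ runs over the lifetime of $a$. Identify the points $(h,0)$ of two strips whenever their indices form a pair at height $h$. This gives a bordered Riemann surface on which $f=h+i(-1)^av$ is holomorphic, with a simple critical point at each saddle. We round off the corners at births and deaths, and call the result the \emph{ribbon} $K$.

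The ribbon is a neighbourhood of the graph $\{v=0\}$. It consists of saddles, flat \emph{arms}, and rounded \emph{leaves}. The line $v=1$ of the $a$th strip is the \emph{side} $a$. We also use wider ribbons $K\subset K_2\subset K_3$, given by $v\le2$ and $v\le3$ and prolonged correspondingly beyond the leaves. Cutting $K$ at the heights $(h_n+h_{n+1})/2$ divides it into compact \emph{slabs} $Q_n$. If $Q$ is a finite union of consecutive slabs, then $Q^+$ denotes its union with the adjacent slabs.

Define $\tau_0$ on $bK$ by $\tau_0=\theta_a$ on the side $a$, away from the leaves. On a leaf, starting a little before its rounded part, let $\tau_0$ vary smoothly with nonvanishing derivative. It is to decrease with $h$ on odd sides and increase with $h$ on even sides. In case (B) it sweeps $[\theta_{2i-1},\theta_{2i}]$ continuously. In case (A) it changes only slightly and has a jump at the extreme point $q$ of the leaf. We call $q$ a \emph{tip}, and denote by $[q]$ the chord joining the two one-sided limits of $e^{i\tau_0}$ at $q$.

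A function $X$ is \emph{admissible} if $\|X-h\|_{C^2}\le1/10$. The norm is taken in the coordinate $f$, and in $\sqrt{f-h_n}$ close to a critical point. For a tip $q$ we set
\[
W_q=[X(q),+\infty)\times[q]\ \text{ at a death},\qquad W_q=(-\infty,X(q)]\times[q]\ \text{ at a birth}.
\]
Let $F$ be harmonic with unimodular boundary values. A \emph{cap} at $p\in bK$ is a closed disc $B\subset K$ bounded by an arc of $bK$ around $p$ and by a crosscut. We require that $F$ map the crosscut diffeomorphically onto a chord, and that RKC apply to $F|_B$.

\begin{lemma}\label{lem:ribbon}
Assume that the ribbon of a schedule is smoothly and properly embedded in a Riemann surface $M$, and let $\delta>0$. One can change the heights, replace $K_3$ by a thin neighbourhood of the same graph, and perturb $\tau_0$ to a function $\tau$, so that the following hold for the conformal structure of $M$.
\begin{itemize}
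\item[\rm(i)] Away from the tips, $\tau'\ne0$, with constant sign on each boundary curve. The values of $e^{i\tau}$ and its one-sided limits at the tips are all distinct. In case {\rm(B)}, the boundary lines are mapped into disjoint closed arcs which accumulate only at one point, outside all of them.
\item[\rm(ii)] There is a harmonic function $X$ on $\mathring K_3$ with $|X-h|<\delta$.
\item[\rm(iii)] Let $X'$ be admissible on $Q$. Let $F$ be harmonic in the interior of $Q^+$, with $|F|\le1$ and $F=e^{i\tau}$ on $bK\cap Q^+$. Then $(X',F)$ is an injective immersion on $Q\setminus bK$, and every point of $bK\cap Q$ has four nested caps with disjoint chords. In case {\rm(A)} with $Q=K$, the sets $W_q$ are disjoint from each other and from the image of $\mathring K$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the models.} Consider an arm, a saddle, or a leaf, with all arms infinitely long. Let $F_0$ be the bounded harmonic extension of $e^{i\tau_0}$. Along an arm, $F_0$ converges exponentially, with derivatives, to the affine parametrization of the chord by $\Im f$. On a saddle or a leaf, RKC shows that $F_0$ is a diffeomorphism of the interior.

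Let $X'$ be admissible. At each boundary point other than a tip, the normal derivative of $|F_0|$ is nonzero by Hopf's lemma. Moreover, either $\tau_0'\ne0$, or $\tau_0'=0$ and $X'$ has nonzero derivative along the boundary. Hence $(X',F_0)$ is an injective immersion up to the boundary, tips excluded.

This property persists for every harmonic $F$ that is sufficiently $C^1$-close to $F_0$ and has the same boundary values near the tip. On a compact part without the tip, this is the stability of embeddings, which is uniform in $X'$ because admissible functions are precompact in $C^1$. Far out on an arm, $X'$ and the component of $F$ along the chord are global coordinates. Two arms pointing in the same direction have disjoint chords. Near a tip, four fixed nested caps of $F_0$ persist, since $F_0$ is a diffeomorphism near their crosscuts. By RKC, $F$ is injective on the largest cap and omits $[q]$ in its interior. The image of the smallest cap is separated by a line from the image of the complement of the largest.

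\emph{Step 2: proof of {\rm(i)} and {\rm(iii)}.} Perturb $\tau_0$ slightly in $C^2$, away from the tips, so that it has negative derivative in $h$ along odd sides and positive derivative along even ones. This gives (i).

Suppose that the gaps $h_{n+1}-h_n$ are large, and that on each slab the perturbation of $\tau_0$ is small and the conformal structure is $C^3$-close to the flat one. By the maximum principle and Schauder estimates, any $F$ as in (iii) is then as $C^1$-close to the models as we wish on the unit neighbourhood of each slab of $Q$. The accuracy needed on a slab depends only on the finitely many chords present there. Two points with the same value of $X'$ lie in one such neighbourhood, and the models of its different components have disjoint closed convex hulls. So injectivity follows from Step~1.

Only deaths occur above a death, and only births below a birth. This gives the claim about $W_q$. At a boundary point which is not a tip, $F$ is a local diffeomorphism up to the boundary, so there are arbitrarily small caps.

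\emph{Step 3: realization in $M$.} Near a saddle, straighten the edges to the coordinate half-axes of a holomorphic chart, and embed $K_3$ by $\eta\sqrt{f-h_n}$ with $\eta>0$ small. Parametrize a neighbourhood of each edge by a diffeomorphism $\gamma$ from a neighbourhood of a real interval. Choose $\gamma$ conformal at the points of that interval and compatible with the charts at its ends. Embed the arm by
\[
h+iy\longmapsto\gamma\big(\sigma(h)+iy\sigma'(h)\big),
\]
joined to the square root by a cut-off far from the saddle. If $\sigma'>0$ and the first four derivatives of $\log\sigma'$ are small, the induced conformal structure is $C^3$-close to the flat one. Such a $\sigma$, with the prescribed behaviour at both ends, exists for every sufficiently large length of the arm. So the gaps can be chosen one after another to meet all requirements.

Finally, $\Delta h$ vanishes near the critical points and is uniformly small elsewhere. The barrier $9-v^2$ shows that a uniformly small correction makes $h$ harmonic. This proves (ii).
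\end{proof}

We fix $\delta$ so small that a harmonic function within $3\delta$ of $h$ on the part of $K_2$ over $Q^+$ satisfies the admissibility bound on $Q$ with $1/20$ in place of $1/10$.

\begin{remark}\label{rem:horns}
In case (A), conclusion (iii) survives two modifications. The first is a small change of the conformal structure inside $K$.

For the second, fix an interior point of the model leaf. In Step~3 we can send its copies in some of the leaves at deaths to prescribed points of $M$. We may then add to $X$ a small multiple of a harmonic function with positive logarithmic poles at these points. The new function agrees with an admissible one outside small discs around the poles, and is no smaller inside them. On these discs $F$ is a diffeomorphism. By Steps~1 and~2, the vertical rays going up from their images meet neither the rest of the surface nor any $W_q$.
\end{remark}

\section{Combs}\label{sec:combs}

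Let $K\subset M$ and $\tau$ be as in Lemma~\ref{lem:ribbon}, and let $x$ be harmonic on $M$, apart from possible poles as in Remark~\ref{rem:horns}. Assume that each component of $M\setminus K$ contains a closed subset of $M$ with a conformal coordinate $G$ onto $\{\Re G\ge0\}$, or onto its quotient by a translation in $2\pi i\Z$. Assume that we are given numbers $Y_j$, larger than a big absolute constant, with $\frac12\le Y_{j+1}/Y_j\le2$ and
\begin{equation}\label{eq:comb}
|\nabla(x-\Re e^G)|\le10^{-6}\big(Y_j|e^G|\big)^{1/2}\quad\text{on }\ \Pi_j=\{\Re G\ge\log Y_j-3,\ |\Im G-j\pi|\le4\pi\}.
\end{equation}
The gradient is taken in the coordinate $G$. We suppress the component from the index $j$.

On $\Pi_j$ write $x=c_j+\Re f_j$, where $f_j$ is holomorphic and equals $e^G$ at $G=\log Y_j+ij\pi$. By \eqref{eq:comb}, $\log f_j$ is a coordinate $C^1$-close to $G$. On the sheet $j\pi<\arg f_j<(j+1)\pi$ put
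\[
y_j=(-1)^j\Im f_j-2Y_j .
\]
Then $(x,y_j)$ are isothermal coordinates on a full half-plane $\{y_j\ge-Y_j\}$, and these half-planes are pairwise disjoint.

\begin{definition}
The sets $D_j=\{y_j>0\}$ are the \emph{faces}, and $\Ccal=M\setminus\bigcup_jD_j$ is the \emph{comb}. Between $D_j$ and $D_{j+1}$ the comb contains a flat half-strip of width comparable to $Y_j$, on which $|x-c_j|\ge10Y_j$. We call it a \emph{tooth}. The teeth point alternately up and down.
\end{definition}

Outside the teeth, points of $\Ccal\cap\Pi_j$ satisfy $\Re G\le\log Y_j+C$. From any point of the line $y_j=-Y_j/2$, the faces other than $D_j$ have harmonic measure at least $c$ in $\Ccal$.

A \emph{labelling} assigns to each face a point $a_j=e^{it_j}$ so that
\begin{equation}\label{eq:gap}
|a_j-a_k|\ge Y_j^{-1/10}\quad\text{for any two distinct faces } D_j,\ D_k.
\end{equation}
Put $\tau_j(x)=t_j\pm Y_j^{-1}\arctan((x-c_j)/Y_j)$. The sign is chosen so that, in the direction of increasing $\Im G$, the function $\tau_j$ varies in the same sense as $\tau$ on the adjacent boundary curve of $K$. Let
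\[
w_j=Y_j^{-20}\exp\big(1000\,(y_j-ix)\big).
\]
The argument of $w_j$ is the same function of the height for all $j$. Take $\Lambda$ from Lemma~\ref{lem:frame}, with $\varepsilon\le1/Y_j$ for all $j$, and let $M_S$ be $M$ with the half-planes $\{|w_j|\ge S\}$ removed. When one face is considered, we write $Y$, $y$ and $s=|w_j|$.

\begin{lemma}\label{lem:extension}
There is a harmonic map $F\colon M_S\to\C$ such that $F|_{\Ccal}$ solves a Dirichlet problem with data in $\D$, and
\[
F=R_j+a_j\big(\Lambda(w_j)-1\big)\quad\text{for } y\ge-Y .
\]
Here $R_j$ is harmonic for $y>-Y$, and
\begin{gather}
R_j(x,0)=(1-Y^{-19})e^{i\tau_j(x)}+O(e^{-Y/4})\quad\text{in } C^2,\label{eq:R0}\\
|\nabla^lR_j|\le CY^{-l}e^{3\max\{y,0\}}\quad\text{for } y\ge-Y/2,\ l=1,2.\label{eq:R1}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi(\xi)$ be a smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. We regard $\chi$ and $P_y=e^{-y|\xi|}$ as Fourier multipliers acting on bounded functions of $x$. The kernel of $(1-\chi)P_Y$ and its first two derivatives have $L^1$-norm $O(e^{-Y/2})$. The function $\varphi_j=(1-Y^{-19})e^{i\tau_j}$ is holomorphic and bounded for $|\Im x|\le Y/2$, so $\chi\varphi_j=\varphi_j+O(e^{-Y/4})$ in $C^2$.

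Put $\Gamma_j=a_j(\Lambda(w_j)-1)$, which is $O(Y^{-20})$ in $C^2$ for $y\le0$. Given a bounded continuous $F$ on $\Ccal$, let $b_j=(F-\Gamma_j)|_{y=-Y}$. Solve the Dirichlet problem on $\Ccal$ with data
\[
\chi\varphi_j+(1-\chi)P_Yb_j+\Gamma_j\quad\text{on } bD_j .
\]
This operation is a contraction of the unit ball in the supremum norm. Let $F$ be its fixed point and put $R_j=F-\Gamma_j$. Then \eqref{eq:R0} holds.

Let $V$ be the bounded harmonic function on $\{-Y\le y\le0\}$ which vanishes for $y=-Y$ and equals $\varphi_j-P_Yb_j$ for $y=0$. By scaling, $\nabla^lV=O(Y^{-l})$ up to the boundary for $l\le3$. Comparing boundary values, we find
\[
R_j=P_{y+Y}b_j+\chi V .
\]
The first term is harmonic for all $y>-Y$. The second continues to $y>0$ as
\[
\big(\chi(\xi)\cosh y\xi\big)V(\cdot,0)+\Big(\chi(\xi)\frac{\sinh y\xi}{\xi}\Big)\partial_yV(\cdot,0).
\]
The kernels of these two multipliers have $L^1$-norm at most $Ce^{3y}$. The same formula applied to the derivatives of $V$ gives \eqref{eq:R1}.
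\end{proof}

\begin{lemma}\label{lem:outer}
The set $\{|F|\ge1\}$ is the union of sets $\{y_j\ge\eta_j(x)\}\cap M_S$, where $\eta_j>0$ and $\eta_j,\eta_j'=O(Y_j^{-17})$. Along the curve $y_j=\eta_j(x)$ we have $F=e^{i\tau_j}+O(Y_j^{-17})$ in $C^1$. The map $(x,F)$ is an injective immersion on $\{|F|\ge1\}$.
\end{lemma}

\begin{proof}
Fix $x_0$ and consider $\ell=1-\Re(e^{-i\tau_j(x_0)}F)$, which is positive on $\Ccal$. By \eqref{eq:gap}, $\ell\ge cY^{-1/5}$ on the boundaries of the other faces, and hence on the line $y=-Y/2$. Therefore $\ell(x_0,-1)\ge cY^{-6/5}$, whereas $\ell(x_0,0)\le2Y^{-19}$. In view of \eqref{eq:R1},
\begin{equation}\label{eq:hopf}
\Re(\bar R_j\partial_yR_j)\ge cY^{-6/5}\quad\text{for } y=0.
\end{equation}
For $y\ge0$ we have $e^{3y}=Y^{0.06}s^{0.003}$, so
\begin{equation}\label{eq:small}
|R_j-a_j|+|\nabla R_j|+Y|\nabla^2R_j|\le CY^{-0.9}(1+s)^{0.01}.
\end{equation}
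In particular, \eqref{eq:hopf} persists in the range $y\ge0$, $s\le2$, whose length is $O(\log Y)$. In that range,
\[
\Re(\bar F\partial_yF)\ge cY^{-6/5}+cs^2-CY^{-0.9}s\ge c'Y^{-6/5}.
\]
By \eqref{eq:small} and Lemma~\ref{lem:frame}(ii), we also have
\begin{equation}\label{eq:relative}
F=a_j\Lambda(w_j)\big(1+O(Y^{-0.9})\big)\quad\text{for } y\ge0 .
\end{equation}
Thus $|F|>1$ for $s\ge1$. The statements about $\eta_j$ now follow from \eqref{eq:R0} and the implicit function theorem.

Fix $x$. Along one face, $|F|$ increases strictly for $s\le2$, and its values for $s\ge2$ exceed those for $s\le1$. For $s\ge1$ we have $\partial_y|\Lambda(w_j)|>|\partial_yR_j|$. So between two such points $|\Lambda|$ changes by more than $R_j$ does. Hence $y\mapsto F$ is an injective immersion.

Suppose that points of different faces $D_j$ and $D_k$ have the same image, and put $Y=\min\{Y_j,Y_k\}$. Their heights agree, so $w_j$ and $w_k$ lie on one radius. By \eqref{eq:relative} and Lemma~\ref{lem:frame}(iii) we get $|a_j-a_k|\le CY^{-0.45}$. This contradicts \eqref{eq:gap}.
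\end{proof}

From now on we widen each tooth up to the curves $|F|=1$.

\begin{lemma}\label{lem:teeth}
The tooth between $D_j$ and $D_{j+1}$ has a crosscut in the range $Y_j^2\le|x-c_j|\le4Y_j^2$ which $F$ maps homeomorphically onto a chord. Beyond the crosscut, $(x,F)$ is an injective immersion. There, $F$ stays strictly on the side of the chord towards which its two boundary values move.
\end{lemma}

\begin{proof}
Use flat coordinates $r=|x-c_j|$ and $v\in[0,W]$, with $W$ comparable to $Y$. The widening changes the estimates below by $O(Y^{-17})$ only. Let $A,A'$ be the limits of $e^{i\tau_j},e^{i\tau_{j+1}}$ along the tooth, and put $\sigma=|A-A'|/2\ge cY^{-1/10}$. Both limits are approached from the same side of the line $AA'$, at angular distance $(1+O(Y/r))/r$. Let $\ell$ be the signed distance to this line, negative on that side.

The Poisson kernel of the strip decays exponentially on the scale $Y$. Therefore \eqref{eq:R0} and rescaled Schauder estimates give
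\[
\partial_vF=(A'-A)/W+O(Y^{-3}),\qquad\partial_rF=O(Y^{-3})\qquad(r\ge Y^2).
\]
This proves that $(x,F)$ is an injective immersion for $r\ge Y^2$. In the same way, for $Y^2\le r\le4Y^2$,
\[
\ell\circ F=-\frac{\sigma}{r}(1+o(1)),\qquad\partial_r(\ell\circ F)=\frac{\sigma}{r^2}(1+o(1)),\qquad|\partial_v(\ell\circ F)|\le C\sigma Y^{-3},
\]
where $o(1)$ refers to $Y\to\infty$. For $r\ge4Y^2$ we get $|\ell\circ F|\le\sigma/(3Y^2)$.

Hence the level set $\ell\circ F=-\sigma/(2Y^2)$ in this range is a graph $r=r(v)$ with $|r'|\le CY$, and $\ell\circ F$ is larger beyond it. Along the graph, $dF/dv=(A'-A)/W+O(Y^{-2})$. So it is the required crosscut.
\end{proof}

\section{Fine combs}\label{sec:fine}

It remains to obtain injectivity on $\{|F|<1\}$. We construct combs whose faces come very close to $K$.

In both cases below, $g$ is a coordinate with values in $\{\Re g>0\}$. Fix a smooth function $\chi_0$ of $\Re g$, equal to $0$ for $\Re g\le2$ and to $1$ for $\Re g\ge3$, and extend it by zero. We have
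\[
d{*}d(\chi_0\Re e^G)=d\alpha,\qquad\alpha=\Re(e^G)\,{*}d\chi_0-\Im(e^G)\,d\chi_0 .
\]
Split $\alpha$ by a partition of unity with unit step in $\Im g$, and apply Lemma~\ref{lem:potential} to the pieces. Their norms will be summable. We obtain a bounded function $E$ such that $\chi_0\Re e^G+E$ is harmonic on $M$. The height function will be
\begin{equation}\label{eq:height}
x=LX+\chi_0\Re e^G+E,
\end{equation}
where $L>0$ is a constant and $X$ is harmonic on $M$ with $|X-h|<2\delta$ on $K_2$.

\subsection{Case (A)}\label{ss:A}
Assume that the components of $M\setminus K$ are punctured discs $\{1<|\Phi_i|<\infty\}$. By Runge approximation, choose $X$ with at most polynomial growth in each $\Phi_i$. We allow the modifications of Remark~\ref{rem:horns}. For large $N$, and integers $N_i$ comparable to $N$, put
\[
g=N_i\log\Phi_i,\qquad G=g-\sqrt N,\qquad L=N^{20},\qquad Y_j=Y=N^{39/2}.
\]
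Then $E=O(Ne^{-\sqrt N})$. Moreover, $|\nabla(LX)|\le CN^{19}|\Phi_i|^d$ for some $d$, and $|\Phi_i|^d\le C(|e^G|/Y)^{1/2}$ on $\Pi_j$. So \eqref{eq:comb} holds for large $N$.

Let $p_j\in bK$ be the point $g=i(j+\frac12)\pi$. Move these points by $O(1/N)$, keeping their order and mutual distances at least $c/N$, so that each tip lies between two consecutive points whose tooth points in the direction of $W_q$. We call these teeth \emph{long} and the others \emph{short}. Then $t_j=\tau(p_j)$ satisfies \eqref{eq:gap}. Let $\pi\colon M\to K$ be the radial retraction. A sequence of such combs is \emph{fine} if $N\to\infty$. In this case we always take $Q=K$.

\subsection{Case (B)}\label{ss:B}
Assume that the closures of the components $H_i$ of $M\setminus K$ are diffeomorphic to a closed half-plane. Divide each $H_i$ by an increasing sequence of semicircles into \emph{rooms}. These are Jordan domains forming a locally finite family.

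We first extend $X$. Exhaust $M$ by compact sets $L_n$ which are unions of initial slabs and initial rooms, starting with $L_0=\varnothing$. Suppose that $X$ is harmonic near $L_n\cup K_2$. Approximate it near $L_n\cup(K_2\cap\{h\le b\})$ by a global harmonic function, with $b$ very large. Patch the two functions by a cut-off on the ribbon near the height $b$, outside $L_{n+1}$. The resulting Laplacian is small and compactly supported. Remove it by a Green potential of the complement of a closed disc that misses $L_{n+1}\cup K_2$. This potential is uniformly small. Induction gives a harmonic $X$ on $M$ with $|X-h|<2\delta$ on $K_2$.

Delete a short arc around the midpoint of each semicircle. We call this arc a \emph{gate} and the two remaining arcs \emph{slits}. Let $K'$ be the union of $K$ and the slits. Then $H_i\setminus K'$ is simply connected. If the gates shrink fast enough, their harmonic measures from a fixed point tend to zero. The Riemann map then sends the boundary line, with each slit traversed on both sides, onto a circle minus one point. We obtain a conformal map
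\[
g\colon H_i\setminus K'\to\{\Re g>0\}
\]
sending this line onto $i\R$. We normalize it so that a fixed compact arc of $bK$ in the first room, away from the slits, goes to $[-iN_i,iN_i]$. The gates and the numbers $N_i$ are our \emph{parameters}.

Consider a sequence of parameter choices in which the gates of one room shrink to points. If it is the first room, assume also that $N_i\to\infty$. Let $\varrho=|g(p^\circ)|$ for a fixed point $p^\circ$ of the room. We claim the following, whatever the other parameters do.
\begin{itemize}
\item[$(*)$] We have $\varrho\to\infty$ and $\varrho\ge cN_i$. A subsequence of $g/\varrho$ converges, uniformly on the closed room and in the spherical metric, to a homeomorphism onto the closed half-plane with $\infty$ added.
\end{itemize}
Indeed, both halves of $i\R$ have harmonic measure bounded below at $g(p^\circ)$. So $g(p^\circ)/\varrho$ stays in a compact subset of the half-plane. The harmonic measure of $[-iN_i,iN_i]$ stays away from $0$ and $1$ for the first room and tends to $0$ for the others. This gives the statements on $\varrho$. The length--area lemma \cite[Section~2.2]{Po}, applied to small crosscuts around boundary points and around the gates, gives equicontinuity. A limit is conformal inside and maps the boundary into the boundary, so it is a homeomorphism by Carath\'eodory's theorem.

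Put
\[
G=g-2\log(g+N_i),\qquad L=1,\qquad Y_j=(|j|+N_i)^{30}.
\]
Since $\Re(dG/dg)>0$, and $\Re G<0$ on $i\R$, the set $\{\Re G\ge0\}$ is a half-plane in the coordinate $G$. We have $|E|\le C\sum_i1/N_i$, which we make smaller than $\delta$. By $(*)$, a unit $g$-disc meeting a given room has small diameter in $M$ once the parameters of that room and its neighbours are beyond some threshold. Then $X$ oscillates by at most $1$ on it. We impose these thresholds for all rooms, and \eqref{eq:comb} follows.

Define $\pi'\colon M\to K'$ by $g\mapsto i\Im g$ outside $K'$. Let $\pi\colon M\to K$ be $\pi'$ followed by the collapse of each slit to its foot. Let $p_j\in bK$ be the image under $\pi$ of the point $g=i(j+\frac12)\pi$. If $\tau$ increases with $\Im g$, set
\[
t_j=\tau(p_j)-\operatorname{sign}(j+\tfrac12)\,(|j|+N_i)^{-2};
\]
otherwise reverse the sign of the correction. By the distortion theorem in the first room, $|\tau(p_0)-\tau(p_{-1})|\ge c_i/N_i$. So for large $N_i$ the labels are strictly monotone, lie in the arc of Lemma~\ref{lem:ribbon}(i), and satisfy \eqref{eq:gap}.

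Consider the finitely many rooms that touch the part of $K_2$ over $Q^+$, together with their neighbours. A sequence of combs is \emph{fine over} $Q$ if the hypothesis of $(*)$ holds for all these rooms. Each parameter is involved in this condition for only finitely many slabs.

\subsection{Injectivity inside the cylinder}
Let $(x_k,F_k)$ and $\pi_k$ belong to a sequence of combs which is fine over $Q$.

\begin{lemma}\label{lem:limit}
Let $|F_k(z_k)|\le1$ and $\pi_k(z_k)\to p\in bK\cap Q^+$.
\begin{itemize}
\item[\rm(i)] If $p$ is not a tip, then $F_k(z_k)\to e^{i\tau(p)}$.
\item[\rm(ii)] If $p$ is a tip, then every limit point of $F_k(z_k)$ lies on $[p]$. If $F_k(z_k)$ converges to an interior point of $[p]$, then the distance from $(x_k/L,F_k)(z_k)$ to $W_p$ tends to zero.
\end{itemize}
Moreover, a subsequence of $(x_k/L,F_k)$ converges locally on $Q\setminus bK$ to a pair $(X',F)$ as in Lemma~\ref{lem:ribbon}{\rm(iii)} or Remark~\ref{rem:horns}.
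\end{lemma}

\begin{proof}
In case (A), put $K'=K$ and $\pi'=\pi$. The following hold over $Q^+$.
\begin{itemize}
\item The map $\pi'$ moves the points of the comb outside the teeth by $o(1)$.
\item Its oscillation on each tooth and on each $bD_j$ is $o(1)$.
\item Every point of $bK'$ is $o(1)$-close to a face.
\end{itemize}
In case (A) these statements are immediate. In case (B) they follow from $(*)$, because $\Re g\le C\log(|g|+N_i)$ on the comb outside $K'$ and the teeth. In that case we also have $|j|+N_i\to\infty$ for the faces in question, so $t_j-\tau(p_j)\to0$.

Consequently, a path of small diameter in the comb which starts outside the teeth has a small image under $\pi$. Faces are connected and not relatively compact. So, if $z_k$ is outside the teeth, Beurling's estimate shows that Brownian motion from $z_k$ leaves the comb through faces with $p_j$ near $p$, with probability tending to one. For $z_k$ in a tooth, apply this at the mouth of the tooth. This proves (i) and the first part of (ii).

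In a short tooth, $F_k$ is within $Ce^{-c|x-c_j|/Y}+o(1)$ of the unit circle. If the limit in (ii) is interior, then either $z_k$ lies in the long tooth at $p$, or $\chi_0e^G=O(Y)$ at $z_k$. Since $Y/L\to0$, the second part follows from \eqref{eq:height}.

The maps $F_k$ are bounded on $K$, and by (i) any limit has the boundary values $e^{i\tau}$. In case (A), $x_k/L\to X$ on $K$. In case (B), the contribution to $E$ from the rooms touching $K_2$ over $Q^+$ tends to zero uniformly. The rest of $E$ is harmonic on that part of $K_2$ and smaller than $\delta$. So the limit is admissible.
\end{proof}

\begin{proposition}\label{prop:inner}
For large $k$, the map $(x_k,F_k)$ is an injective immersion on $\{|F_k|<1\}\cap\pi_k^{-1}(Q)$, with the poles of $x_k$ removed.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are points $z_k\ne z_k'$ with the same image, or points $z_k=z_k'$ where the map is not an immersion. We may assume that $\pi_k(z_k)\to p$, $\pi_k(z_k')\to p'$, $F_k(z_k)\to P$, and that the limit $(X',F)$ exists.

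If $p,p'\notin bK$, we contradict the fact that $(X',F)$ is an injective immersion, since the convergence is locally $C^1$. (Near a pole we use that $F$ is a local diffeomorphism.) Assume then that $p\in bK$. If $|P|=1$, then $p'=p$ by Lemmas~\ref{lem:limit} and~\ref{lem:ribbon}(i). If $|P|<1$, then $p$ is a tip, and $p'=p$ by Lemma~\ref{lem:limit}(ii) and the disjointness property of $W_p$.

Take four nested caps $B^0\subset\dots\subset B^3$ for $F$ at $p$, with no corner at the foot of a slit. For $B=B^l$, prolong its crosscut at both ends up to the curves $|F_k|=1$, by arcs whose images under $\pi_k$ shrink to the corners. This arc $\alpha_k$ cuts off a part of $\{|F_k|<1\}$. Remove from that part the ends of the teeth beyond the crosscuts of Lemma~\ref{lem:teeth}. We obtain a Jordan domain $B_k$, bounded by $\alpha_k$ and an arc $\beta_k$.

On the relevant part of each face, $|\tau_j'|\ge cY_j^{-4}$. The labels progress monotonically around the circle, and their gaps exceed the oscillations of the $\tau_j$. So, by Lemmas~\ref{lem:outer} and~\ref{lem:teeth}, $F_k$ maps $\beta_k$ monotonically onto a convex arc made of circular arcs and chords. The curve $F_k(\alpha_k)$ converges uniformly to the chord of $B$, and the convergence is $C^1$ away from its ends.

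We claim that the Jacobian of $F_k$ has no zeros in $B_k^0$ for large $k$. Otherwise there are affine functions $\ell_k$ with $|\nabla\ell_k|=1$ such that $\ell_k\circ F_k$ vanishes at a critical point in $B^0_k$. Pass to a limit $\ell$. The line $\{\ell=0\}$ meets the circle at most twice, so it avoids both ends of the chord of one of $B^1,B^2,B^3$. For that cap, $\ell_k\circ F_k$ changes sign at most once on $\alpha_k$ and at most twice on $\beta_k$. This contradicts Rad\'o's lemma.

Now take $B=B^0$ and put $P_k=F_k(z_k)$. This point stays away from $F_k(\alpha_k)$. Suppose that $P_k$ lies in the closed circular segment cut off by one of the chords in $F_k(\beta_k)$. That segment is either tiny or belongs to the long tooth, so it misses $F_k(\alpha_k)$. By the maximum principle, $P_k\notin F_k(B_k)$. The segments of different teeth are disjoint. Hence $z_k$ and $z_k'$ lie in the end of the same tooth, contrary to Lemma~\ref{lem:teeth}.

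In the remaining case, $z_k,z_k'\in B_k$, and $F_k(bB_k)$ winds at most once around $P_k$. Since the Jacobian has constant sign on $B_k$, the point $P_k$ has at most one preimage there, and it is a regular point. This is again a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

If $M$ has hyperbolic ends, let $M_1$ be obtained by filling in all punctures. Otherwise fill in all punctures but one. Let $\mathsf g$ be the genus of $M_1$, let $m$ be its number of ends, and let $Z=M_1\setminus M$.

\emph{Step 1: the ribbon.} Choose $n>\max\{m,\#Z\}$ and start with the births of $\{2i-1,2i\}$ for $i\le n$. Join each of the last $m-1$ pairs to $\{1,2\}$ by a \emph{tube}, that is, by a saddle followed by its inverse. Then, for $i=2,\dots,n-m+1$, perform the saddle
\[
\{1,2i-2\},\{2i-1,2i\}\longrightarrow\{2i-2,2i-1\},\{1,2i\}.
\]
For $i=2$, follow it by $\mathsf g$ tubes on the same quadrilateral. Finally, let all pairs die.

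The ribbon is connected, has $m$ boundary curves, and has Euler characteristic
\[
n-\big(2(m-1)+(n-m)+2\mathsf g\big)=2-2\mathsf g-m .
\]
By Lemma~\ref{lem:ribbon} we realize it as $K\subset M_1$, with complementary annuli $\{1<|\Phi_i|<\rho_i\}$. We place $Z$ in leaves as in Remark~\ref{rem:horns}. Extending the annuli to $\{1<|\Phi_i|<\infty\}$ gives a surface $\widehat M\supset M_1$. We apply Subsection~\ref{ss:A} to $\widehat M$, with a function $X$ having poles at $Z$.

\emph{Step 2: a proper embedding.} By Lemma~\ref{lem:outer} and Proposition~\ref{prop:inner}, the harmonic map
\[
(x,F)\colon\widehat M_S\setminus Z\to\R\times\C
\]
is an injective immersion for large $N$ and any $S\ge10$. It is also proper. Indeed, there are finitely many teeth and faces. We have $|x|\to\infty$ along the teeth and at $Z$. On a face, a divergent sequence with bounded height has $|w_j|\to S$, so $|F|\to\infty$ by \eqref{eq:relative} and Lemma~\ref{lem:frame}(iv).

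If $M$ has no hyperbolic end, then $\widehat M\setminus Z=M$, and we conclude by taking $S=\infty$.

\emph{Step 3: correcting the conformal structure.} Assume now that all $\rho_i$ are finite. Choose $N_i=\lfloor N/\log\rho_i\rfloor$, and choose $S$ so that the removed half-planes are $\{y_j\ge e^N\}$. Then $M_N:=\widehat M_S\setminus Z$ has the same genus and the same numbers of punctures and hyperbolic ends as $M$.

For any $\eta>0$ and large $N$, the $i$th end of $M_N$ contains $\{1<|\Phi_i|<\rho_i-\eta\}$. Its complement is connected and contains $2N_i$ almost radial, almost equally spaced curves from $|\Phi_i|=\rho_i+\eta$ to infinity. So $M_N\to M$ in the sense of kernels. The normalized universal coverings then converge, as in \cite{Hej}: they form a normal family, any limit maps into $M$, and the Schwarz lemma identifies it with the covering of $M$. Hence the marked Fuchsian groups converge. This means that $M_N\to M$ in the reduced Teichm\"uller space $\mathcal T$ of $M$, a manifold of finite dimension $d$ (see \cite{Ab}). If $d=0$ we are done.

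A nonzero holomorphic quadratic differential cannot vanish on a disc. So smooth Beltrami differentials supported in a disc in $\mathring K\setminus Z$ span the tangent space of $\mathcal T$. This gives a dominating spray of conformal structures $M^\mu$ with core $M^0=M$, all equal outside that disc. Here $\mu$ ranges over a small closed ball $\mathbb B\subset\R^d$, and $\mu\mapsto[M^\mu]$ is the restriction of a chart of $\mathcal T$.

Adding a small bounded potential to $X$ gives functions $X^\mu$ which are harmonic for these structures and depend continuously on $\mu$. The function $E$ in \eqref{eq:height} is unique up to a constant, so it can also be chosen continuously. By Remark~\ref{rem:horns} we may fix $\mathbb B$ so small that Lemma~\ref{lem:ribbon}(iii) holds for every $\mu\in\mathbb B$. The proof of Proposition~\ref{prop:inner} applies unchanged along sequences $\mu_k\to\mu$. Thus, for large $N$, \emph{all} the surfaces $M_N^\mu$, $\mu\in\mathbb B$, admit proper harmonic embeddings into $\R^3$.

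By the kernel argument above, $\mu\mapsto[M_N^\mu]$ is continuous and converges uniformly to $\mu\mapsto[M^\mu]$ as $N\to\infty$. In the chart, it is a map $\Theta_N\colon\mathbb B\to\R^d$ uniformly close to the identity. Brouwer's theorem, applied to $\mu-\Theta_N(\mu)$, gives a zero of $\Theta_N$. For this $\mu$, the surface $M_N^\mu$ is biholomorphic to $M$. \qed

\section{Surfaces of arbitrary topology}\label{sec:all}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
An open Riemann surface of finite genus is biholomorphic to a domain in a once-punctured compact one, so Theorem~\ref{thm:main} applies. Assume that $M$ has infinite genus.

\emph{Step 1: the ribbon.} Identify the ends of $M$ with those of a locally finite rooted tree in which every vertex has a child. Decompose the tree into disjoint rays joined by single edges. Do it so that a ray tends to a nonplanar end of $M$ whenever some nonplanar end lies beyond its first vertex. Replace the rays by planes and the joining edges by connecting tubes. To each plane with a nonplanar end, join one further plane by a divergent sequence of tubes. The resulting orientable surface has the same ends and the same nonplanar ends as $M$. Hence it is diffeomorphic to $M$ \cite{Ri}.

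List the planes and tubes in a sequence, with each tube after the two planes that it joins and with the tubes along each ray in their given order. Replace the $i$th plane by the birth of $\{2i-1,2i\}$, and each tube by a saddle and its inverse. This is a schedule of kind (B). Its ribbon, with a half-plane attached along each boundary line, is the surface just described. So we may apply Lemma~\ref{lem:ribbon} and Subsection~\ref{ss:B}, with $S=\infty$.

\emph{Step 2: choice of the parameters.} Put $Z_n=e^{i\tau}(bK\cap Q_n)$. We claim that there is $d_n\in(0,1/n)$ such that the following hold once the parameters associated with $Q_{n-2}\cup\dots\cup Q_{n+2}$ are beyond some threshold.
\begin{itemize}
\item[(1$_n$)] $(x,F)$ is an injective immersion on $\{|F|<1\}\cap\pi^{-1}(Q_n\cup Q_{n+1})$.
\item[(2$_n$)] $\Re(\bar\zeta F)\le1-d_n$ on $\{|F|<1\}\cap\pi^{-1}(Q_l)$ whenever $\zeta\in Z_n$ and $|l-n|\ge2$.
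\item[(3$_n$)] $|F-e^{i\tau\circ\pi}|<d_n$ on $\{|F|<1\}\cap\pi^{-1}(Q_n)\setminus K$.
\end{itemize}
Condition (1$_n$) follows from Proposition~\ref{prop:inner}.

For (2$_n$), let $\Sigma$ be the union of the cross-sections separating $Q_{n-1}\cup Q_n\cup Q_{n+1}$ from the rest of $K$. Along any fine sequence, the limit values of $F$ over $\Sigma$ avoid the compact set $Z_n$, by Lemmas~\ref{lem:limit} and~\ref{lem:ribbon}(i). This gives $d_n$, a threshold, and the inequality over $\Sigma$. The labels are monotone along each boundary line, and different lines use different arcs. So, after decreasing $d_n$, the inequality also holds on the curves $|F|=1$ beyond $\Sigma$. The harmonic measure representation of $F$ now gives (2$_n$). Condition (3$_n$) then follows from Lemma~\ref{lem:limit}(i).

Each parameter is subject to finitely many thresholds. So all these conditions can be met simultaneously.

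\emph{Step 3: conclusion.} By Lemma~\ref{lem:outer} and (1$_n$), the map $(x,F)$ is an immersion. Two distinct points with the same image would lie in $\{|F|<1\}$, over nonadjacent slabs. They cannot both lie in $K$, since $|x-h|<3\delta$ there. Conditions (2$_n$) and (3$_n$) exclude the other cases. Thus $(x,F)$ is injective.

Finally, let $z_k$ be a divergent sequence in $M$ whose images converge. The map is proper on $K$, on each tooth, and on each closed face. So, along a subsequence, $z_k$ lies outside $K$ and $\pi(z_k)$ diverges. By (3$_n$) and \eqref{eq:relative}, the limit has the form
\[
\big(x_*,\ a_*\Lambda_0(se^{-1000ix_*})\big),\qquad s\ge0,
\]
where $a_*$ is an accumulation point of the labels. By \eqref{eq:gap}, $|a_*-a_j|\ge Y_j^{-1/10}$ for all $j$. The last paragraph of the proof of Lemma~\ref{lem:outer} shows that this limit is not in the image of $M$. Hence $(x,F)$ is a homeomorphism onto its image.
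\end{proof}

\end{document}
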